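\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\BC}{\texttt{BallClear}}
\newcommand{\TE}{\texttt{TeamExplore}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Prob}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\Exp}[1]{\mathbf{E}\left[#1\right]}

\title{Competitively Exploring a Weighted Graph with a Team}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A team of $k$ agents must visit every vertex of an unknown edge-weighted graph with $n$ vertices as quickly as possible. We give a randomized algorithm that is $O(\log^9 n)$-competitive on all graphs and for all team sizes. We show that the dependence on $n$ cannot be removed, and that for $k\le n$ the optimal deterministic ratio is $\min\{k,n/k\}$ up to poly-log factors.
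\end{abstract}

\section{Introduction}

Teams of robots are used to search mines, caves and damaged buildings for which there is no reliable map. Each robot reports what it finds, and a coordinator decides where everyone goes next. One hopes that a larger team finishes proportionally sooner. Without a map, however, many robots may be sent down long passages that all lead to the same room.

The standard model of this task is the online graph exploration problem of \cite{KP94}, which was extended to teams in \cite{HKLT14}. The input is a connected undirected graph $G$ with $n\ge2$ vertices and positive edge lengths. There are $k$ agents, who start at a root $\rho$, move along edges at speed at most one, and share all their information. When an agent visits a vertex, the team learns the length of each incident edge and the name of its other endpoint. Nothing else about $G$ is known in advance, not even $n$. The cost is the time until every vertex has been visited and every agent is back at $\rho$. An algorithm is $c$-competitive if on every graph its expected cost is at most $c\cdot\OPT$, where $\OPT$ is the least cost achievable by $k$ agents who know $G$. The graph is fixed before the algorithm makes any random choice.

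Let $d$ be the shortest path metric of $G$, let $D=\max_v d(\rho,v)$, and let $M$ be the length of a minimum spanning tree. The edges traversed by the team connect all the vertices, so
\begin{equation}\label{eq:opt}
\OPT\ \ge\ \max\{D,\ M/k\}.
\end{equation}
One agent who always walks to the nearest unvisited vertex finishes in time $O(M\log n)$ \cite{RSL77}. Leaving the other agents at the root is therefore $O(k\log n)$-competitive. To our knowledge, no algorithm for general weighted graphs has been shown to do substantially better than one that uses a single agent. The question we address is whether the factor $k$ can be removed at a poly-log price.

\subsection{Prior Related Work}

For one agent, the ratio $O(\log n)$ is achieved in \cite{RSL77,MMS12}, and a sublogarithmic ratio was recently obtained in \cite{Kli26}. A lower bound of $4$ is given in \cite{Bal26}.

Exploration by teams has been studied mostly on trees. An $O(k/\log k)$-competitive algorithm is given in \cite{FGKP06}, and a deterministic lower bound of $\Omega(\log k/\log\log k)$ in \cite{DLS07}. The algorithm of \cite{OS14} recurses on depth and obtains a subpolynomial ratio, losing a logarithmic factor on each level of the recursion. In terms of $k$ alone, the ratio was improved to $O(\sqrt k)$ in \cite{CM24} and recently to $O(\log^2k)$ in \cite{CM26}. These results do not carry over to weighted graphs in any evident way, as a spanning tree chosen online may be much deeper than $D$ and much longer than $M$.

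Beyond trees, there are constant-competitive algorithms for weighted cycles and tadpole graphs \cite{HKLT14,ABF24}, and an $O(\log^2n)$-competitive algorithm for grids with rectangular obstacles \cite{OS12}. Unweighted graphs can be explored in time $O(D)$ by a very large team, of size $Dn^{1+\Omega(1)}$ \cite{DDKPU15}. A related problem, in which every edge must be traversed, is solved for two agents in \cite{Cos24}, which also surveys how little is known for general graphs.

Our main design idea comes from a different subject. Bender, Gilbert, Krishnan and Pruhs \cite{BGKP20} give a posted-price algorithm for online metrical search on a tree metric. They run the multiplicative weights algorithm \cite{AHK12} at every scale of a hierarchical decomposition, with experts that drop out over time. If an expert can be charged at most $H$ before it drops out, then the algorithm is charged about $(1+\eta)H+(\ln N)/\eta$, where $N$ is the number of experts. They take $\eta$ to be the reciprocal of the number of scales, so the factors $1+\eta$ multiply to a constant and only the additive terms accumulate.

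\subsection{Our Contribution}

We determine both the randomized and the deterministic competitive ratio of the problem up to poly-log factors.

In Section \ref{sec:lower} we show what cannot be hoped for. Every deterministic algorithm has ratio $\Omega(\min\{k,n/k\})$. Every randomized algorithm has ratio $\Omega(\min\{k,\log n/\log k\})$, which is $\Omega(\log n/\log\log n)$ when $k$ is about $\log n$. So, unlike on trees, no bound that depends only on $k$ can be $o(k)$.

In Section \ref{sec:clear} we give an algorithm \BC\ that visits all the vertices within a given distance of the root. To clear a ball, it first clears the concentric ball of about half the radius. It then clears, in parallel, balls of about half the radius around the vertices just outside. Exploring in recursive strips is familiar from \cite{ABRS99,OS14}. We must overcome three difficulties.

The first is that the number of agents that each smaller ball needs is unknown. Dividing the agents evenly loses a logarithmic factor per scale. Following \cite{BGKP20}, we make each smaller ball an expert, whose loss is roughly the fraction of its agents that it is not putting to good use. Doubling the radius then multiplies the total loss by only $2+\eta$, apart from an additive term.

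The second is that balls overlap, so many large balls may need the same small one. We let them share it, and we round all their fractional allocations together. The rounding error is then one agent per small ball, no matter how many large balls use it.

The third is that the small balls must have well separated centers if their number is to be bounded in terms of $M$. But the distance between two unvisited vertices is unknown. We choose the centers by sending agents to clear tiny balls around random candidates. This is our only use of randomness. The analysis as a whole bounds the running time by a critical path term plus a total work term, in the spirit of list scheduling \cite{Gra69}.

In Section \ref{sec:explore} we use \BC\ to obtain the $O(\log^9n)$-competitive algorithm \TE. Omitting the random choices gives a deterministic $O((1+n/k)\log^4n)$-competitive algorithm. In particular, for $k=\sqrt n$ randomization reduces the ratio from polynomial to poly-logarithmic. This contrasts with trees, where randomization is conjectured not to be an important resource \cite{CM25}. We have not optimized the exponent $9$, and the right exponent remains open.

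\section{Lower Bounds}\label{sec:lower}

Both lower bounds hide tight clusters at the ends of long edges.

\begin{definition}
A clustered star consists of a root $\rho$ and a set of outer vertices that is partitioned into groups. Each outer vertex is joined to $\rho$ by an edge of length $1$, called its spoke. Any two vertices of the same group are joined by an edge whose length is the reciprocal of the number of vertices of the graph.
\end{definition}

If there are at most $k$ groups then $\OPT\le3$, since one agent can be sent to each group. The first visit to a group reveals all of its members, and we then say that they are \emph{discovered}. Nothing is learned between discoveries. At the moment of a discovery, let $F$ be the set of previously undiscovered vertices whose spoke holds an agent at a point other than $\rho$. Then $|F|\le k$. Call the discovery \emph{narrow} if $F$ is contained in one group.

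\begin{observation}\label{obs:narrow}
If there are $h$ groups and every discovery is narrow, then the cost is at least $h$.
\end{observation}
\begin{proof}
A narrow discovery reveals one group. Initially, and just after a narrow discovery, every agent is at distance at least $1$ from every undiscovered vertex.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $2\le k\le n$. On graphs with at most $n$ vertices, every deterministic algorithm has competitive ratio $\Omega(\min\{k,n/k\})$, and every randomized algorithm has competitive ratio $\Omega(\min\{k,\log n/\log k\})$.
\end{theorem}
\begin{proof}
Let $1\le h\le k$. Against a deterministic algorithm, take $hk$ outer vertices and form the groups as the algorithm runs. When an agent reaches an undiscovered vertex, extend $F$ to a set of $k$ undiscovered vertices and make this set a group. The algorithm behaves in the same way on the resulting fixed graph, and every discovery is narrow. So the ratio is at least $h/3$ on a graph with $hk+1$ vertices.

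For randomized algorithms, by Yao's principle it suffices to consider a deterministic algorithm on a random graph. Let $K=4k^2$, and partition the outer vertices uniformly at random into groups of sizes $K,K^2,\ldots,K^h$. Condition on the groups discovered so far. This determines the set $F$ of the next discovery, and leaves the partition of the remaining vertices uniform. Each member of $F$ lies outside the largest remaining group with probability at most $2/K$. So all discoveries are narrow with probability at least $1-2hk/K\ge1/2$. The ratio is thus at least $h/6$ on graphs with at most $2K^h$ vertices.

In each case take the largest $h\le k$ that $n$ permits. If there is none then the claim is trivial.
\end{proof}

\section{The Algorithm \BC}\label{sec:clear}

Subsection \ref{sub:desc} describes the algorithm, except for the distribution $p_\tau$ with which it divides agents. That distribution is defined in subsection \ref{sub:loss}. Subsection \ref{sub:correct} shows that the algorithm is correct and that its steps are fast on average. Subsection \ref{sub:cost} bounds the number of steps.

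\subsection{Algorithm Description}\label{sub:desc}

\begin{definition}
An edge is known if one of its endpoints has been visited, and a vertex is known if it is an endpoint of a known edge. Let $\hat d$ be the current shortest path metric of the known edges. A vertex $u$ is $R$-clear if every vertex $x$ with $d(u,x)\le R$ has been visited.
\end{definition}

Note that $\hat d\ge d$, and that $\hat d$ never increases.

\begin{observation}\label{obs:known}
If $u$ is $R$-clear and $d(u,x)\le R$, then $\hat d(u,x)=d(u,x)$. If $u$ is visited and $y$ is the first unvisited vertex on a shortest path starting at $u$, then $\hat d(u,y)=d(u,y)$.
\end{observation}
\begin{proof}
In both cases every edge of the relevant shortest path has a visited endpoint.
\end{proof}

The input to \BC\ is a real $Z>0$ and a power of two $J\ge8$. The agents start at $\rho$, and some vertices may have been visited earlier. Set
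\[
N=2^J,\qquad B=4J^3,\qquad \eta=\frac1J,\qquad \epsilon=\frac1{4J},\qquad T=2^{11}J^8N,
\]
and define the integer $g$ by $2^g=B/\epsilon=16J^4$. For each \emph{level} $j\in\{0,\ldots,J\}$ set
\[
r_j=\frac{2^{j+1}Z}{N},\qquad \delta_j=\frac{r_j}{2^{g+1}},\qquad R_j=r_j-j\delta_j,\qquad j^*=\max\{0,j-g\}.
\]
Since $J\le2^g$ we have $r_j/2\le R_j\le r_j$. Hence for $j\ge1$,
\begin{equation}\label{eq:radii}
R_j+\delta_j=2R_{j-1}\le r_j,\qquad R_{j^*}\ge\delta_j,\qquad R_J\ge Z.
\end{equation}

\begin{definition}~
\begin{itemize}
\item A task is a pair $(u,j)$ of a known vertex $u$, called its anchor, and a level $j$. Its purpose is to make $u$ an $R_j$-clear vertex. Every task is initially unfinished. An unfinished task of positive level is in stage 1, 2 or 3, and it starts in stage 1.
\item For each $j\ge1$ the algorithm keeps a growing set of $j$-centers, which is initially empty. A vertex is $j$-covered if it is within distance $\delta_j$ of a $j$-center in the metric $d$.
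\item The algorithm runs in steps $t=0,1,2,\ldots$. A $j$-block is a set of steps of the form $\{a2^j,\ldots,(a+1)2^j-1\}$ for an integer $a$.
\end{itemize}
\end{definition}

A task acquires a set of vertices called its \emph{targets} when it enters stage 2, and a set of centers called its \emph{experts} when it enters stage 3. An expert $c$ of a task of level $j$ is \emph{alive} in a $j$-block if $(c,j-1)$ is unfinished at the start of that block.

\medskip\noindent
{\bf Algorithm \BC:} Each step has three parts.

\smallskip\noindent
\emph{Assignment.} The task $(\rho,J)$ always holds all $k$ agents. For $j=J,J-1,\ldots,1$, if a $j$-block begins with this step, then every unfinished task $\tau=(u,j)$ passes each agent that it holds to a task of lower level. That task then also holds the agent, until the $j$-block ends.
\begin{enumerate}
\item In stage 1, every agent is passed to $(u,j-1)$.
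\item In stage 2, each agent independently picks a uniformly random target $y$ of $\tau$ among those that are not $j$-covered, and is passed to $(y,j^*)$.
\item The stage 3 tasks of level $j$ act together. Let $X(\tau)$ be the number of agents held by $\tau$, let $p_\tau$ be the distribution on its alive experts, and let $m_c=\sum_\tau X(\tau)p_\tau(c)$. Each agent of $\tau$ is passed to $(c,j-1)$ for some alive expert $c$ of $\tau$, in such a way that each $(c,j-1)$ receives at most $\lceil m_c\rceil$ agents by this rule.
\end{enumerate}
The tasks that hold a given agent form a \emph{chain} of decreasing levels. The chain starts at $(\rho,J)$, and it ends at a task that is finished or has level $0$.

\smallskip\noindent
\emph{Movement.} Every agent walks along a shortest known path to the anchor of the last task of its chain, and waits for the others to arrive. The unfinished tasks $(u,0)$ that hold an agent are then handled one at a time. While there is an unvisited $y$ with $\hat d(u,y)\le R_0$, one agent makes an \emph{excursion} from $u$ to $y$ and back along a shortest known path. Then $(u,0)$ is declared finished.

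\smallskip\noindent
\emph{Bookkeeping.} For $j=1,\ldots,J$, if a $j$-block ends with this step, do the following. First consider in turn each vertex $y$ for which $(y,j^*)$ is finished, and make $y$ a $j$-center unless there already is a $j$-center within distance $\delta_j/2$ of $y$. Then apply these rules, in order, to each task $(u,j)$.
\begin{enumerate}
\item If it is in stage 1 and $(u,j-1)$ is finished, then it enters stage 2. Its targets are the vertices $y$ that are unvisited and satisfy $\hat d(u,y)\le R_j$ at this moment.
\item If it is in stage 2 and all its targets are $j$-covered, then it enters stage 3. For each target, one $j$-center within distance $\delta_j$ of that target is made an expert.
\item If it is in stage 3 and $(c,j-1)$ is finished for each of its experts $c$, then it is declared finished.
\end{enumerate}

The algorithm halts with \emph{success} when $(\rho,J)$ is finished, and with a \emph{timeout} if this has not happened after $T$ steps. It halts with an \emph{overflow} if more than $N$ vertices are known. Overflow is checked at the start, after the walks of each step, and after each excursion.

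\medskip
The assignment required in stage 3 exists. The numbers $X(\tau)p_\tau(c)$ form a fractional solution to a bipartite flow problem with integer supplies $X(\tau)$ and integer capacities $\lceil m_c\rceil$, so there is an integral solution. The tests that refer to $d$ can be carried out online, as we show in Lemma \ref{lem:clear}.

\subsection{The Definition of $p_\tau$}\label{sub:loss}

\begin{definition}\label{def:loss}
The loss $\lambda_t(\tau)\in[0,1]$ of a task $\tau=(u,j)$ in step $t$ is $0$ if $\tau$ holds no agent in that step. Otherwise it depends on the state of $\tau$ at the start of the step:
\[
\lambda_t(\tau)=
\begin{cases}
1 & \text{if $\tau$ is finished or $j=0$,}\\
\lambda_t(u,j-1) & \text{if $\tau$ is in stage 1,}\\
f(\tau) & \text{if $\tau$ is in stage 2,}\\
\sum_c p_\tau(c)\,\lambda_t(c,j-1) & \text{if $\tau$ is in stage 3.}
\end{cases}
\]
To define $f(\tau)$, let $Y(\tau)$ be the set of targets of $\tau$ that are not $j$-covered at the start of the current $j$-block. Then $f(\tau)$ is the fraction of $Y(\tau)$ that is $j$-covered at the end of the block.
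\end{definition}

\begin{definition}
A round of a task $\tau$ of level $j$ is a $j$-block in which $\tau$ is in stage 3 and holds an agent. The charge to an alive expert $c$ in a round is the average of $\lambda_t(c,j-1)$ over the steps of the round. The weight of $c$ is $e^{-\eta L}$, where $L$ is the sum of its charges in the earlier rounds of $\tau$. In each round, $p_\tau$ is the distribution on the alive experts that is proportional to their weights.
\end{definition}

These definitions are by induction on the level. The losses of a task of level $j$ are determined by the end of the current $j$-block, so each $p_\tau$ is available when it is needed. The next lemma is the usual multiplicative weights bound \cite{AHK12}, with experts that drop out as in \cite{BGKP20}.

\begin{lemma}\label{lem:mw}
Let $\tau$ be a task of level $j$, each of whose experts is charged at most $H$ in total. Then the total loss of $\tau$ in stage 3 is at most $2^j(1+\eta)\left(H+\frac{\ln N}{\eta}\right)$.
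\end{lemma}
\begin{proof}
Consider rounds $1,\ldots,s$ of $\tau$. Let $a_i$ be the mean charge in round $i$ under $p_\tau$, so the loss of $\tau$ in that round is $2^ja_i$. Let $W_i$ and $W_i'$ be the total weight of the experts that are alive in round $i$, before and after they are charged for it. For $x\in[0,1]$ we have $e^{-\eta x}\le1-(1-e^{-\eta})x\le1-\frac{\eta x}{1+\eta}$, and so
\[
W_i'\le W_i\exp\left(-\frac{\eta a_i}{1+\eta}\right).
\]
We have $W_1\le N$, and $W_{i+1}\le W_i'$ because experts only drop out. Some expert is alive in round $s$, so $W_s'\ge e^{-\eta H}$. Hence $\frac{\eta}{1+\eta}\sum_ia_i\le\eta H+\ln N$.
\end{proof}

\subsection{Correctness and Movement}\label{sub:correct}

\begin{lemma}\label{lem:clear}
If $(u,j)$ is finished then $u$ is $R_j$-clear. Moreover, the bookkeeping can be done using only $\hat d$.
\end{lemma}
\begin{proof}
We use induction on $j$. If $(u,0)$ is finished, then $u$ was visited and no unvisited $y$ had $\hat d(u,y)\le R_0$. So $u$ is $R_0$-clear by Observation \ref{obs:known}.

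Now let $j\ge1$ and $d(u,x)\le R_j$. When $(u,j)$ entered stage 2, the vertex $u$ was $R_{j-1}$-clear. Suppose that $x$ was unvisited at that time, and let $y$ be the first unvisited vertex on a shortest path from $u$ to $x$. By Observation \ref{obs:known}, $y$ became a target. Let $c$ be the expert chosen for $y$. Then
\begin{align*}
d(c,x)&\le\delta_j+d(u,x)-d(u,y) &&\text{as $y$ is on a shortest path from $u$ to $x$}\\
&\le\delta_j+R_j-R_{j-1} &&\text{as $y$ was unvisited and $u$ was $R_{j-1}$-clear}\\
&=R_{j-1} &&\text{by \eqref{eq:radii}.}
\end{align*}
Since $(c,j-1)$ is finished, $x$ has been visited.

By \eqref{eq:radii}, every $j$-center and every candidate for being a $j$-center is thus $\delta_j$-clear. So by Observation \ref{obs:known}, all distances of at most $\delta_j$ from such a vertex are known exactly.
\end{proof}

\begin{lemma}\label{lem:time}
If $T'$ is a multiple of $N$, then the first $T'$ steps take time at most $\left(8(J+1)\frac{T'}{N}+4\right)Z$.
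\end{lemma}
\begin{proof}
When a task of level $j$ passes an agent on, the known distance between the two anchors is at most $R_j+\delta_j\le r_j$. So if a chain contains a task of level at most $i$, then the last anchor of the chain is within known distance $r_1+\cdots+r_i\le2r_i$ of the anchor of that task.

Consider a step $t$, and let $i\le J$ be the largest level for which an $i$-block begins at $t$. If $t>0$, then the tasks above level $i$ have the same states and make the same assignments as in step $t-1$. So for each agent, either its chain is unchanged, or its old and new chains share a task of level at most $i$. Hence its walk has length at most $4r_i$. This also holds for $t=0$, when $i=J$ and the agent is at $\rho$. At most $T'/2^i$ steps have a given value of $i$, so the walks take time at most
\[
\sum_{i=0}^J4r_i\frac{T'}{2^i}=8(J+1)\frac{T'}{N}Z.
\]
Each excursion visits a new vertex, so there are at most $N$ excursions. They take time at most $2r_0N=4Z$.
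\end{proof}

\subsection{Cost Analysis}\label{sub:cost}

We first bound the total loss of a task. The bound holds for every outcome of the random choices, regardless of how many agents the task receives and when it receives them.

\begin{lemma}\label{lem:loss}
Let $\tau$ be a task of level $j$. The total loss of $\tau$ over the steps at whose start it is unfinished is at most $B2^j$. The total loss of $\tau$ over the $(j+1)$-blocks at whose start it is unfinished is at most $B2^{j+1}$.
\end{lemma}
\begin{proof}
Let $b_0=1$ and $b_j=(1+\eta/2)b_{j-1}+2J^2$. We show by induction that the first total is at most $b_j2^j$. The second total exceeds the first by at most the length of one $(j+1)$-block, so it is then at most $(b_j/2+1)2^{j+1}$.

A task of level $0$ finishes in the first step in which it holds an agent. Now let $j\ge1$ and $H=b_{j-1}/2+1$. By induction, a task of level $j-1$ has loss at most $H2^j$ over the $j$-blocks at whose start it is unfinished. This bounds the loss of $\tau$ in stage 1. It also shows that each expert of $\tau$ is charged at most $H$, so Lemma \ref{lem:mw} applies to stage 3.

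In stage 2, a block that reduces the number of uncovered targets from $a$ to $a'$ has $f(\tau)=\frac{a-a'}{a}\le\sum_{i=a'+1}^{a}\frac1i$. There are at most $N$ targets, so the loss in stage 2 is at most $(1+\ln N)2^j$. The loss in all three stages, divided by $2^j$, is therefore at most
\begin{align*}
&H+(1+\ln N)+(1+\eta)\left(H+\frac{\ln N}{\eta}\right)\\
&\qquad\le(1+\eta/2)b_{j-1}+4+J+J(J+1) &&\text{as $\ln N\le J=1/\eta$}\\
&\qquad\le b_j &&\text{as $J\ge8$.}
\end{align*}
Finally, $b_j\le(1+\eta/2)^J(1+2J^3)\le\sqrt e\,(1+2J^3)\le B$, and so also $b_j/2+1\le B$.
\end{proof}

The last line is where the factor $1+\eta$ matters. With any constant larger than one in its place, $b_J$ would be polynomial in $N$.

We next group the vertices by their true distances. The algorithm does not know these groups.

\begin{definition}
Fix a closed walk of length $2M$ through all the vertices of $G$. For $j\ge1$, cut the walk into $n_j\le1+4M/\delta_j$ arcs of length at most $\delta_j/2$. A $j$-cell is the set of vertices whose first occurrence lies in a given arc.
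\end{definition}

The $j$-cells partition the vertices and have diameter at most $\delta_j/2$. So each $j$-cell contains at most one $j$-center.

For a $j$-block and a $j$-cell $Q$, let $A_Q$ be the number of agents that are held by a stage 2 task of level $j$ and pick a target in $Q$. Conditioned on everything before these picks, $A_Q$ is a sum of independent indicator variables, with mean
\[
\mu_Q=\sum_\tau X(\tau)\frac{|Y(\tau)\cap Q|}{|Y(\tau)|},
\]
where the sum is over the stage 2 tasks of level $j$. Call a run of \BC\ \emph{balanced} if $A_Q\le(1+\epsilon)\mu_Q+B$ for every level $j\ge1$, every $j$-block and every $j$-cell $Q$.

\begin{lemma}\label{lem:balanced}
A run is balanced with probability at least $1-2^{-J}$.
\end{lemma}
\begin{proof}
Under the conditioning above, $\Exp{e^{\epsilon A_Q}}\le e^{(e^\epsilon-1)\mu_Q}\le e^{\epsilon(1+\epsilon)\mu_Q}$. By Markov's inequality,
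\[
\Prob{A_Q>(1+\epsilon)\mu_Q+B}\le e^{-\epsilon B}=e^{-J^2}.
\]
There are at most $\sum_{j\ge1}T/2^j\le T$ pairs of a level and a block. For each pair, at most $N$ cells contain a known vertex, and the other cells have $A_Q=0$. So the failure probability is at most $TNe^{-J^2}=2^{11}J^84^Je^{-J^2}$, which is at most $2^{-J}$ for $J\ge8$.
\end{proof}

We now relate the losses to the number of steps. If $\tau'$ directly follows $\tau$ in the chain of an agent in step $t$, call $\lambda_t(\tau')-\lambda_t(\tau)$ an \emph{increment}. Its level and stage are those of $\tau$. The last task of every chain has loss $1$, so the increments along a chain sum to $1-\lambda_t(\rho,J)$. The increments of stage 1 are zero.

Suppose that $T'$ is a multiple of $N$, and that $(\rho,J)$ is still unfinished after $T'$ complete steps. Let $I_2(j)$ and $I_3(j)$ be the sums of the increments of level $j$ in stages 2 and 3, over all agents and all these steps. Applying Lemma \ref{lem:loss} to $(\rho,J)$ gives
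\begin{equation}\label{eq:telescope}
kT'-kBN\ \le\ \sum_{j=1}^J\big(I_2(j)+I_3(j)\big).
\end{equation}

\begin{lemma}\label{lem:three}
$I_3(j)\le B2^jn_j$.
\end{lemma}
\begin{proof}
Fix a step $t$. Let $x_c\le\lceil m_c\rceil$ be the number of agents that $(c,j-1)$ has received from stage 3 tasks. By Definition \ref{def:loss}, the contribution of this step is
\[
\sum_cx_c\lambda_t(c,j-1)-\sum_\tau X(\tau)\sum_cp_\tau(c)\lambda_t(c,j-1)
=\sum_c(x_c-m_c)\lambda_t(c,j-1),
\]
which is at most $\sum_{c:\,m_c>0}\lambda_t(c,j-1)$. If $m_c>0$, then $(c,j-1)$ was unfinished at the start of the current $j$-block. So by Lemma \ref{lem:loss}, each $j$-center contributes at most $B2^j$ over all steps. There are at most $n_j$ such centers.
\end{proof}

\begin{lemma}\label{lem:two}
In a balanced run, $I_2(j)\le2\epsilon kT'+B2^jn_j$.
\end{lemma}
\begin{proof}
Fix a $j$-block. Let $\mathcal C$ be the set of $j$-cells that are entirely $j$-covered at the end of the block but not at its start. By the definition of $f$,
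\begin{equation}\label{eq:closed}
\sum_{Q\in\mathcal C}\mu_Q\ \le\ \sum_\tau X(\tau)f(\tau)\ \le\ k,
\end{equation}
where $\tau$ ranges over the stage 2 tasks of level $j$.

Consider an agent that such a task passes to $(y,j^*)$. There are two cases.

In the first case, $(y,j^*)$ is unfinished at the end of the block. Then $j^*\neq0$, so $j^*=j-g$. By Lemma \ref{lem:loss}, the loss of $(y,j^*)$ during the block is at most $B2^{j-g}=\epsilon2^j$.

In the second case, $(y,j^*)$ is finished at the end of the block. Then the bookkeeping leaves a $j$-center within distance $\delta_j/2$ of $y$, and this center covers the whole cell of $y$. As $y$ was not covered at the start of the block, its cell is in $\mathcal C$. So at most $\sum_{Q\in\mathcal C}A_Q$ agents are in this case, and for each of them the loss of $(y,j^*)$ during the block is at most $2^j$.

The contribution of the block to $I_2(j)$, divided by $2^j$, is therefore at most
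\begin{align*}
\epsilon k+\sum_{Q\in\mathcal C}A_Q-\sum_\tau X(\tau)f(\tau)
&\le\epsilon k+\sum_{Q\in\mathcal C}(A_Q-\mu_Q) &&\text{by \eqref{eq:closed}}\\
&\le\epsilon k+\sum_{Q\in\mathcal C}(\epsilon\mu_Q+B) &&\text{as the run is balanced}\\
&\le2\epsilon k+B|\mathcal C| &&\text{by \eqref{eq:closed}.}
\end{align*}
The set $\mathcal C$ depends on the random picks, but this does no harm, since balance holds for all cells at once. There are $T'/2^j$ blocks, and each cell belongs to $\mathcal C$ in at most one of them.
\end{proof}

\begin{theorem}\label{thm:clear}
\BC\ always halts within time $O(J^9Z)$. If it succeeds, then $\rho$ is $Z$-clear. If $Z\ge M/k$, then the probability of a timeout is at most $2^{-J}$.
\end{theorem}
\begin{proof}
The first claim is Lemma \ref{lem:time} with $T'=T$. The second follows from Lemma \ref{lem:clear} and \eqref{eq:radii}. For the third, by Lemma \ref{lem:balanced} it suffices to show that a balanced run cannot time out. If it did, then \eqref{eq:telescope} and Lemmas \ref{lem:three} and \ref{lem:two} would give
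\[
kT-kBN\ \le\ 2\epsilon JkT+2B\sum_{j=1}^J2^jn_j\ =\ \frac{kT}{2}+2B\sum_{j=1}^J2^jn_j.
\]
Since $\delta_j=2^{j-g}Z/N$ and $M\le kZ$,
\[
\sum_{j=1}^J2^jn_j\ \le\ 2N+J\cdot4\cdot2^gN\frac MZ\ \le\ 2N+64J^5Nk.
\]
Hence $T\le2BN+4B(2N+64J^5N)=(40J^3+1024J^8)N<2^{11}J^8N$, which contradicts the definition of $T$.
\end{proof}

\section{The \TE\ Algorithm}\label{sec:explore}

It remains to find suitable values of $Z$ and $J$, which we do by doubling. Subsection \ref{sub:tedesc} describes the algorithm. Subsection \ref{sub:teanalysis} analyzes it, along with its deterministic variant.

\subsection{\TE\ Description}\label{sub:tedesc}

{\bf Algorithm \TE:} Initially $J=8$, and $Z$ is the length of the shortest edge at $\rho$. Repeat the following.
\begin{enumerate}
\item Call \BC\ with parameters $Z$ and $J$, and with all tasks and centers reset. Then every agent retraces its route to $\rho$.
\item If every known vertex has been visited, then stop.
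\item If the call overflowed then double $J$, and otherwise double $Z$.
\end{enumerate}
Since $G$ is connected, the algorithm stops only when every vertex has been visited.

\subsection{\TE\ Analysis}\label{sub:teanalysis}

\begin{theorem}\label{thm:main}
For every $k$, \TE\ is $O(\log^9n)$-competitive on all connected weighted graphs with $n$ vertices.
\end{theorem}
\begin{proof}
The parameter $J$ is doubled only when $n>2^J$, so $J\le\max\{8,2\log_2n\}$ throughout. The calls made with a given value of $Z$ use distinct powers of two for $J$. By Theorem \ref{thm:clear}, these calls and their return trips take total time $O(Z\log^9n)$.

Initially $Z\le D\le\OPT$. Let $Z^*\le2\,\OPT$ be the first value in the doubling sequence that is at least $\OPT$. Consider any value $Z\ge Z^*$. By \eqref{eq:opt} we have $Z\ge D$ and $Z\ge M/k$. So a successful call visits every vertex, and $Z$ is doubled only after a timeout. Whatever happened earlier, the probability that some call with this value of $Z$ times out is at most $2^{-8}+2^{-16}+2^{-32}+\cdots<1/4$. The expected cost is therefore at most
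\[
O(\log^9n)\left(2Z^*+\sum_{i\ge1}4^{-i}2^iZ^*\right)=O(\log^9n)\cdot\OPT.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:det}
There is a deterministic $O((1+n/k)\log^4n)$-competitive algorithm. Consequently, for $2\le k\le n$ the optimal deterministic competitive ratio is $\min\{k,n/k\}$ up to a factor of $O(\log^4n)$.
\end{theorem}
\begin{proof}
Modify \BC\ by removing the centers, stage 2 and the timeout. A task that leaves stage 1 now enters stage 3 at once, with its targets as its experts. No random choices remain.

The proofs of Lemmas \ref{lem:mw}, \ref{lem:clear}, \ref{lem:time} and \ref{lem:loss} still apply, with each target serving as its own expert. The proof of Lemma \ref{lem:three} gives $I_3(j)\le B2^jn$, since only $n$ vertices can be experts. So \eqref{eq:telescope} becomes $kT'-kBN\le2BNn$, and each call halts within $O(BN(1+n/k))$ steps. By Lemma \ref{lem:time} it takes time $O(J^4(1+n/k)Z)$.

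Every call now either overflows or succeeds, so \TE\ never uses a value of $Z$ above $2D$. Summing over the values of $Z$ and $J$ as in Theorem \ref{thm:main}, the cost is $O((1+n/k)D\log^4n)$. The first claim follows from \eqref{eq:opt}. The second follows by combining it with the $O(k\log n)$ ratio of a single agent and with Theorem \ref{thm:lower}.
\end{proof}

\end{document}
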